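\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Generalized Fermat equations]{On the generalized Fermat equations\\ $x^{2n}+y^{2n}=z^r$ and $x^r+y^r=z^n$}
\author{Claude}
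\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\geq 5$ be any prime. We prove that the generalized Fermat equation
\[x^{2n}+y^{2n}=z^r\]
has no solutions in non-zero coprime integers once $n$ is large in terms of $r$. For large $n$, we also prove that $x^r+y^r=z^n$ has no such solutions with $z$ even and, if $r$ is regular, none with $r\mid z$. The proofs combine a Frey elliptic curve with a Frey abelian variety whose mod~$p$ representation is unramified at $2$. They need no computation of modular forms and no large image conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Consider the generalized Fermat equation
\begin{equation}\label{eq:GFE}
x^p+y^q=z^r, \qquad p,q,r\in\Z_{\geq 2}, \quad \tfrac1p+\tfrac1q+\tfrac1r<1.
\end{equation}
We call an integer solution $(a,b,c)$ of this equation, or of a variant with a coefficient, \emph{primitive} if $\gcd(a,b)=1$ and \emph{non-trivial} if $abc\neq0$. Darmon and Granville~\cite{DG} proved that each signature $(p,q,r)$ has finitely many primitive solutions. The Fermat--Catalan conjecture predicts that only finitely many triples $(a^p,b^q,c^r)$ arise from all signatures together. Darmon~\cite{Dar00} proposed to treat families with one varying exponent by means of Frey abelian varieties. In general this meets two obstacles: the irreducibility of the residual representations is conjectural, and the relevant spaces of Hilbert newforms are too large to compute.

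In this paper we overcome both obstacles for two families that depend on an arbitrary prime $r\geq5$. The first is
\begin{equation}\label{eq:I}
x^{2n}+y^{2n}=dz^r.
\end{equation}
For $d=1$ it was solved by Bennett~\cite{Ben} when $r=5$. Anni and Siksek~\cite{AS} treated $x^{2\ell}+y^{2m}=z^r$ for $r\leq13$, and Michaud-Jacobs~\cite{MJ} for $r=17$, apart from a few small exponents. For other $r$, the asymptotic results of \cite[Theorem 2]{AS} and Sahoo~\cite{Sah} require hypotheses on elliptic curves, $S$-unit equations or class groups over $\Q(\zeta_r)^+$. Our main result has no hypothesis of this kind.

\begin{theorem}\label{thm:I}
Let $r\geq5$ be a prime and $d$ an odd positive integer. For all integers $n$ that are sufficiently large in terms of $r$ and $d$, equation~\eqref{eq:I} has no non-trivial primitive solutions.
\end{theorem}

This gives the Fermat--Catalan conjecture along each of the families $(2n,2n,r)$.

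\begin{corollary}\label{cor:FC}
For every integer $r\geq2$, there are only finitely many $(a,b,c,n)\in\Z^4$ with $a^{2n}+b^{2n}=c^r$, $\gcd(a,b)=1$, $abc\neq0$, and $n\geq2$.
\end{corollary}

The second family is
\begin{equation}\label{eq:II}
x^r+y^r=dz^n.
\end{equation}
For $d=1$, the trivial solution $(1,0,1)$ obstructs the modular method, and attention has centred on solutions with $2\mid c$ or $r\mid c$. These have been excluded for a few small $r$; see e.g.~\cite{BCDF19,BCDF25}. For large prime exponents, Mocanu~\cite{Moc} excluded even $c$ under conditions on the prime $2$ and on the narrow class number of $\Q(\zeta_r)^+$. Very recently, Billerey, Chen, Dieulefait, and Freitas~\cite[Theorem 1.4]{BCDF26} excluded odd $c$ divisible by $r$, for large prime exponents, when $5\leq r<3000$ and $2$ is inert in $\Q(\zeta_r)^+$. Using work of Freitas and Mocanu on even $c$, they removed the parity condition for $143$ of these $250$ primes. We settle the even case for all $r$, and the case $r\mid c$ for all regular $r$.

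\begin{theorem}\label{thm:II}
Let $r\geq5$ be a prime and $d$ an odd positive integer. For all sufficiently large integers $n$, equation~\eqref{eq:II} has no non-trivial primitive solutions $(a,b,c)$ with $2\mid c$.
\end{theorem}

\begin{theorem}\label{thm:III}
Let $r\geq5$ be a regular prime and $d\in\{1,r\}$. For all sufficiently large integers $n$, equation~\eqref{eq:II} has no non-trivial primitive solutions $(a,b,c)$ with $r\mid c$.
\end{theorem}

If $r$ divides $a^r+b^r$, then so does $r^2$. Hence for $d=r$ the condition $r\mid c$ is automatic. For $d=1$, our theorems combine with the result of~\cite{BCDF26} as follows.

\begin{corollary}\label{cor:first}
Let $r\geq5$ be a prime. Suppose that $r$ is regular, or that $r<3000$ and $2$ is inert in $\Q(\zeta_r)^+$; this covers all $r<157$. For all sufficiently large $n$, every non-trivial primitive solution $(a,b,c)$ of $x^r+y^r=z^n$ satisfies $\gcd(c,2r)=1$.
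\end{corollary}

The bounds on $n$ are ineffective, since we use Faltings' theorem.

The paper is organized as follows. In Section~\ref{sec:curves}, we attach to a solution one of Darmon's `even' Frey varieties and determine its reduction. Section~\ref{sec:LL} contains the level lowering and irreducibility statements, and Section~\ref{sec:mod} proves modularity. In Section~\ref{sec:multi}, we bring in a Frey elliptic curve and prove Theorems~\ref{thm:I} and~\ref{thm:II}. Theorem~\ref{thm:III} is proved in Section~\ref{sec:regular}. In Section~\ref{sec:scope}, we explain why both Frey objects are needed and what remains open.

\subsection*{Notation and conventions}

We fix a prime $r\geq5$ and an odd positive integer $d$. We write $K_N=\Q(\zeta_N)^+$ and $K=K_r$, and let $\fr$ be the prime of $K$ above $r$. For every prime $\ell$ we fix an embedding $\Qbar\hookrightarrow\Qbar_\ell$.

Let $F,E\subset\Qbar$ be totally real number fields. An \emph{RM variety} over $F$ with multiplication by $E$ is an abelian variety $A/F$ of dimension $[E:\Q]$ with an action of $\calO_E$ defined over $F$. It gives a compatible system of representations $\rho_{A,\ell}:G_F\to\mathrm{GL}_2(\Qbar_\ell)$ with cyclotomic determinant~\cite{Rib}. We write $a_\fq(A)\in\calO_E$ for the trace of Frobenius at a good prime $\fq$, and $\rhobar_{A,\ell}$ for the semisimplified reduction over $\Fbar_\ell$. A \emph{newform} is a cuspidal Hilbert newform of parallel weight $2$ and trivial character. We call $A$ \emph{modular} if its compatible system is that of a newform. Reduction is \emph{toric} if the identity component of the special fibre of the N\'eron model is a torus.

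\section{Reduction to superelliptic curves}\label{sec:curves}

Let $(a,b,c)$ be a non-trivial primitive solution of~\eqref{eq:I} (Case~I) or of~\eqref{eq:II} (Case~II). Put
\[w=ab\ \text{ in Case I},\qquad w=c\ \text{ in Case II}.\]
In Case I the integer $w$ is even, since otherwise $dc^r\equiv2\pmod4$. So each of our three theorems says that a certain prime $\ell\in\{2,r\}$ cannot divide $w$ when $n$ is large.

It suffices to prove such a statement for prime exponents. Indeed, suppose that it holds for all primes larger than $B$, and take a solution of exponent $n\geq 2$ with $\ell\mid w$. Any prime $q\mid n$ gives a solution of exponent $q$ in which $w$ is replaced by $w^{n/q}$, so $q\leq B$. The signatures $(2q,2q,r)$ and $(r,r,q)$ satisfy the inequality in~\eqref{eq:GFE}. By~\cite[Theorem 2]{DG}, which allows coefficients, there are finitely many primitive solutions with $q\leq B$. As $|w|\geq2$, this bounds $n$.

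From now on $n=p$ is a prime, and `large' means large in terms of $r$ and $d$.

\subsection{Descent}

Define $t\in\Q\smallsetminus\{0,1\}$ and a rational function $\varphi$ by
\begin{equation}\label{eq:t}
\begin{aligned}
\text{Case I:}&& t&=\frac{a^{2p}}{dc^r}, & 1-t&=\frac{b^{2p}}{dc^r}, & \varphi(s)&=\frac{(s^r+1)^2}{4s^r};\\
\text{Case II:}&& t&=-\frac{a^r}{b^r}, & 1-t&=\frac{dc^p}{b^r}, & \varphi(s)&=s^r.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:descent}
There are a number field $L\supseteq\Q(\zeta_{3r})$ and a finite set $\mathcal H\subset\Z[U,V]$ of non-zero binary forms, depending only on $r$ and $d$, with the following properties.
\begin{enumerate}[\rm(i)]
\item Each $H\in\mathcal H$ has at least three distinct roots in $\PP^1(\C)$, and all its roots are real.
\item We have $H(u,v)=d^2w^{2p}$ for some $H\in\mathcal H$ and coprime integers $u,v$.
\item We have $t=\varphi(s)$ for some $s\in L$.
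\end{enumerate}
\end{lemma}

\begin{proof}
In Case I, the Gaussian integer $\beta=a^p+ib^p$ is coprime to $\bar\beta$, and $\beta\bar\beta=dc^r$. So $\beta=\gamma(u+iv)^r$, where $u,v$ are coprime integers and $\gamma\in\Z[i]$ lies in a finite set depending on $r$ and $d$. Take
\[H=d^2\,\bigl(\operatorname{Re}\gamma(U+iV)^r\bigr)^2\bigl(\operatorname{Im}\gamma(U+iV)^r\bigr)^2.\]
Its roots are the $2r$ solutions of $\bigl((U+iV)/(U-iV)\bigr)^{2r}=(\bar\gamma/\gamma)^2$. They are real because the right hand side has absolute value $1$. Moreover $t=(\beta+\bar\beta)^2/(4\beta\bar\beta)=\varphi(s)$ for $s=(\gamma/\bar\gamma)^{1/r}(u+iv)/(u-iv)$.

In Case II, take $s=-a/b$, $u=a^2+b^2$, $v=ab$, and
\[H=(U+2V)\prod_{j=1}^{(r-1)/2}\bigl(U+(\zeta_r^j+\zeta_r^{-j})V\bigr)^2.\]
Then $H(u,v)=(a^r+b^r)^2$, and $H$ has $(r+1)/2\geq3$ distinct roots.
\end{proof}

\subsection{The Frey varieties}

The varieties below realize the even Frey representations of signatures $(p,p,r)$ and $(r,r,p)$ found by Darmon~\cite{Dar00}. Golfieri Madriaga and Pacetti~\cite{GP} studied their ramification in the language of hypergeometric motives, and pointed out that they are tame at $2$. We prove the properties we need from an explicit model.

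Let $N\in\{3,r,3r\}$, and let $k,m$ be integers such that $m$ and $m'=m+2k$ are prime to $N$. Let $C_N=C_N(t)$ be the smooth projective curve
\begin{equation}\label{eq:C}
C_N:\quad Y^N=f(X),\qquad f(X)=t^kX^m\Bigl(\frac{X-1}{X-t}\Bigr)^{m'},
\end{equation}
and let $J_N$ be its Jacobian. Except in Lemma~\ref{lem:models}, we always take
\[(k,m,m')=(0,1,1)\ \text{ in Case I},\qquad (k,m,m')=(1,2,4)\ \text{ in Case II}.\]

The cover $C_N\to\PP^1$ is totally ramified over $0,1,t,\infty$ and unramified elsewhere, so $C_N$ has genus $N-1$. Let $\sigma$ be the automorphism $Y\mapsto\zeta_NY$. By the Lefschetz formula, every non-trivial character of $\langle\sigma\rangle$ occurs twice in the Tate module of $J_N$. Since $f(t/X)=1/f(X)$, there is also an involution $\iota(X,Y)=(t/X,1/Y)$, defined over $\Q$, with $\iota\sigma\iota=\sigma^{-1}$.

Let $J_N^{\mathrm{new}}\subseteq J_N$ be the abelian subvariety belonging to the characters of exact order $N$, and put
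\[A_N=A_N(t)=(1+\iota)J_N^{\mathrm{new}}.\]
This abelian variety is defined over $\Q$. It has dimension $[K_N:\Q]$, because $\iota$ interchanges the eigenspaces of inverse characters. In particular, $A_3$ is an elliptic curve. The endomorphism $\sigma+\sigma^{-1}$ preserves $A_N$, is defined over $K_N$, and generates a ring isomorphic to $\calO_{K_N}$.

To normalize this isomorphism, let $\zeta\in\mu_{3r}$ act on $C_N$ by $Y\mapsto\zeta^{3r/N}Y$. Fix characters $\chi_3,\chi_r$ of $\mu_{3r}$ of orders $3$ and $r$, and put $\chi_{3r}=\chi_3\chi_r$. Then $\chi_N$ is a character of $\langle\sigma\rangle$, and we identify $\sigma+\sigma^{-1}$ with $\chi_N(\sigma)+\chi_N(\sigma)^{-1}$. In this way $A_N$ is an RM variety over $K_N$. On $G_{\Q(\zeta_N)}$, the representation $\rho_{A_N,\ell}$ is isomorphic to the $\chi_N$-eigenspace of the Tate module of $J_N$.

Counting points gives, for all but finitely many primes $\fq$ of $\Q(\zeta_{3r})$,
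\begin{equation}\label{eq:trace}
a_\fq(A_N)=-\sum_{x\in\F_q\smallsetminus\{0,1,t\}}\chi_N\bigl(f(x)^{(q-1)/3r}\bigr),
\end{equation}
where $\F_q$ is the residue field and $\mu_{3r}$ is identified with its reduction. The substitution $x\mapsto t/x$ shows that the sum is unchanged when $\chi_N$ is inverted.

\subsection{Semistable models}

A node of a model over a discrete valuation ring has \emph{thickness} $e$ if its local equation is $\xi\eta=\pi^e$, with $\pi$ a uniformizer. The next lemma allows residue characteristic $2$, which is essential for us.

\begin{lemma}\label{lem:models}
Let $N\in\{3,r\}$. Let $R$ be a complete discrete valuation ring of characteristic zero, with algebraically closed residue field, in which $N$ is invertible. Let $t\neq0,1$ lie in its fraction field.
\begin{enumerate}[\rm(a)]
\item If $\ord(t)=\ord(t-1)=0$, then $C_N$ has good reduction.
\item Suppose that $e=\ord(t-1)>0$, or that $e=\ord(t)>0$ and $N\mid k$, or that $e=-\ord(t)>0$ and $N\mid k+m$. Then $C_N$ has a semistable model whose special fibre consists of two projective lines meeting in $N$ nodes, each of thickness $e$.
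\item Suppose that $N\mid\ord(t)$. Suppose also that $\ord(t)>0$ and $N\nmid k$, or that $\ord(t)<0$ and $N\nmid k+m$. Then $C_N$ has a semistable model whose special fibre consists of two smooth curves meeting in one node. In particular, $J_N$ has good reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a function $h$ on a smooth $R$-curve has as its divisor a sum of disjoint sections with multiplicities prime to $N$. Then the normalization of the curve in $Y^N=h$ is smooth over $R$: \'etale locally, it is obtained by taking an $N$-th root of a unit or of a coordinate. This proves (a), and takes care of all points other than the nodes in what follows.

Let $\ord(t-1)>0$. Put $\xi=X-1$ and $\eta=(t-1)/(X-1)$, and consider the model $\xi\eta=t-1$ of $\PP^1$ inside $\PP^1_R\times\PP^1_R$. On it, the function $f=t^k(1+\xi)^m(1-\eta)^{-m'}$ is a unit at the node, and its divisor consists of four disjoint sections, two through each component. So the normalization is \'etale over the node. Over each component it is a cyclic cover, totally ramified at two points and unramified elsewhere, hence a projective line. This is the first case of (b).

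Let $\ord(t)>0$. Put $\xi=X$ and $\eta=t/X$, and consider the model $\xi\eta=t$. Then
\[f=(\eta/\xi)^k\,h,\qquad h=\Bigl(\frac{\xi-1}{1-\eta}\Bigr)^{m'}.\]
If $N\mid k$, the cover is isomorphic to $Y^N=h$, and the previous argument applies. Suppose instead that $N\nmid k$ and $N\mid\ord(t)$. Write $t=\tau^N$ with $\tau\in R$, so that $f=\tau^{Nk}\xi^{-2k}h$. In the completed local ring at the node, $h$ is an $N$-th power, and the cover is obtained by adjoining $\xi'=\xi^{1/N}$. Its normalization is $R[[\xi',\eta']]/(\xi'\eta'-\tau)$, a single node. With $Y_1=\tau^{-k}Y$ and $Y_2=\tau^kY$, the two components of the special fibre are the smooth projective curves
\begin{equation}\label{eq:components}
Y_1^N=\xi^{-2k}(\xi-1)^{m'},\qquad Y_2^N=\eta^{2k}(\eta-1)^{-m'}.
\end{equation}

Finally, the substitution $X\mapsto tX$ replaces $(t;k,m,m')$ by $(1/t;-k-m,m,-m')$. This reduces the case $\ord(t)<0$ to the case $\ord(t)>0$.
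\end{proof}

Let $S$ be a finite set of rational primes. We call an RM variety $A$ \emph{$(S,p)$-finite} if, at every prime $\fq$ not above $S$, it has good or toric reduction and $A[p]$ extends to a finite flat group scheme over the completed local ring. For $\fq\nmid p$, the last condition says that $A[p]$ is unramified.

\begin{proposition}\label{prop:finite}
Let $t$ be as in~\eqref{eq:t}, and let $S$ be the set of primes dividing $rd$. Then $A_r(t)/K$ is $(S,p)$-finite. At a prime $\fq\nmid rd$, its reduction is toric if $\fq\mid w$ and good otherwise.
\end{proposition}

\begin{proof}
All these properties can be checked over the completed maximal unramified extension of $K_\fq$. They also pass to abelian subvarieties; for finiteness, take the schematic closure. So we may apply Lemma~\ref{lem:models} to $J_r$. The prime $\fq$ divides at most one of $a,b,c$. By~\eqref{eq:t}, we are in case (a) or (c) if $\fq\nmid w$, and in case (b) with $p\mid e$ if $\fq\mid w$.

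In case (b), let $\mathcal J$ be the N\'eron model of $J_r$. The identity component of its special fibre is a torus of dimension $r-1$. The component group is the cokernel of the pairing on the first homology of the dual graph in which each edge is weighted by its thickness \cite[IX, 11.5 and 12.5]{SGA7}. This pairing is divisible by $p$, so the $p$-torsion of the component group has order $p^{r-1}$. Thus both fibres of the separated, quasi-finite, flat group scheme $\mathcal J[p]$ have rank $p^{2(r-1)}$, and $\mathcal J[p]$ is finite.
\end{proof}

\subsection*{Overview of the argument}

Suppose that $w$ is even. Then $A_r(t)$ has toric reduction above $2$, while its mod $p$ representation is unramified there. Once the level can be lowered, this contradicts the Ramanujan bound for large $p$. The main difficulty is irreducibility. It follows if $A_r(t)$ has good reduction at one fixed prime, but a priori $w$ could be divisible by all small primes. We exclude this with an elliptic curve built from Lemma~\ref{lem:descent}, for which irreducibility rests on Merel's theorem.

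The passage of irreducibility from a Frey elliptic curve to a Frey variety appears, for signature $(5,5,p)$, in~\cite{BCDF25}. Chen and Koutsianas~\cite{CK} used Darmon's varieties for signature $(p,p,5)$ to treat solutions with $2\mid ab$ and $5\nmid ab$.

\section{Level lowering and irreducibility}\label{sec:LL}

We use the following form of~\cite[Th\'eor\`eme 3.2.2]{BD}. In part (a), the additional hypothesis made there for $\ell=5$ is removed by~\cite[Theorem 1.1]{KT}; see also~\cite[\S2]{FLS}.

\begin{theorem}\label{thm:lifting}
Let $A$ be an RM variety over a totally real field $F$, and let $\ell$ be an odd prime. Suppose that $\rhobar=\rhobar_{A,\ell}$ arises from a newform and is irreducible on $G_{F(\zeta_\ell)}$.
\begin{enumerate}[\rm(a)]
\item The variety $A$ is modular.
\item Let $\ell\geq7$. Let $\Sigma$ be a finite set of primes of $F$ containing those above $\ell$ and those where $\rhobar$ ramifies. For each $\fq\in\Sigma$, choose a lift $\rho_\fq$ of $\rhobar|_{G_{F_\fq}}$ with cyclotomic determinant, which for $\fq\mid\ell$ is crystalline with Hodge--Tate weights $\{0,1\}$. Then $\rhobar\simeq\rhobar_{g,\ell}$ for a newform $g$ whose level is supported on $\Sigma$ and prime to $\ell$, such that at each $\fq\in\Sigma$ not above $\ell$, the representations $\rho_{g,\ell}$ and $\rho_\fq$ have the same inertial type, including the monodromy operator.
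\end{enumerate}
\end{theorem}

For the rest of this section, fix totally real fields $F,E$ and a finite set $S$ of rational primes. Let $p\geq7$ be a prime outside $S$ that is unramified in $F$. Let $A/F$ be an $(S,p)$-finite RM variety with multiplication by $E$, and write $\rhobar=\rhobar_{A,p}$.

Let $\fq\mid p$ have residue degree $f_\fq$. By Raynaud~\cite[Corollaire 3.4.4]{Ray}, each character of the inertia group $I_\fq$ that occurs in $\rhobar$ has the form
\begin{equation}\label{eq:raynaud}
\psi^{\nu_0+\nu_1p+\dots+\nu_{j-1}p^{j-1}},\qquad \nu_i\in\{0,1\},
\end{equation}
where $\psi$ is a fundamental character of level $j$. We can take $j=2f_\fq$ in general, and $j=f_\fq$ if the character extends to $G_{F_\fq}$. The cyclotomic character is the one with all $\nu_i=1$.

\begin{proposition}\label{prop:LL}
There is a finite set $\mathcal G$ of newforms over $F$, of level supported above $S$ and depending only on $F,E,S$, with the following properties. Suppose that $A$ is modular and $\rhobar$ is irreducible.
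\begin{enumerate}[\rm(a)]
\item We have $\rhobar\simeq\rhobar_{g,p}$ for some $g\in\mathcal G$ which is a twist of Steinberg at each prime above $S$ where $A$ has potentially toric reduction.
\item If $A$ has toric reduction at a prime $\fq$ not above $S$, then $p$ is bounded in terms of $F,E,S$, and $\fq$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $\rhobar$ is irreducible on $G_{F(\zeta_p)}$. If not, then $\rhobar\simeq\rhobar\otimes\varepsilon$, where $\varepsilon$ is the quadratic character of the cyclic extension $F(\zeta_p)/F$. As $\varepsilon$ is ramified at $\fq\mid p$, the ratio of the two characters of $I_\fq$ in $\rhobar$ has order $2$. By~\eqref{eq:raynaud}, this ratio is $\psi^\kappa$ with $\kappa=\sum_i(2\nu_i-1)p^i$. But $\psi$ has order $p^j-1$, and
\[0<|2\kappa|\leq 2(p^j-1)/(p-1)<p^j-1,\]
a contradiction.

Now apply Theorem~\ref{thm:lifting}(b), with $\Sigma$ the set of primes above $S\cup\{p\}$. Above $S$ we take the lift $\rho_{A,p}$. Its conductor exponents are bounded in terms of $F$, $S$, and $\dim A$ by~\cite{BK}. Above $p$, the representation $\rhobar$ is finite flat with cyclotomic determinant. So it has a crystalline lift with weights $\{0,1\}$, by Fontaine--Laffaille theory~\cite[Lemma 2.4.1]{CHT}, and an unramified twist makes the determinant cyclotomic. The resulting newform has bounded level, which proves (a).

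For (b) we may assume $\fq\nmid p$. Frobenius acts on the character group of the torus through a root of unity in $E$, that is, through $\pm1$. Hence $\tr\rhobar(\Frob_\fq)=\pm(\Nm\fq+1)$, and $p$ divides the norm of
\[a_\fq(g)^2-(\Nm\fq+1)^2.\]
This number is non-zero because $|a_\fq(g)|\leq2\sqrt{\Nm\fq}$ by~\cite{Bla}, and $g$ lies in a finite set.
\end{proof}

The next criterion is of the kind given in~\cite{BCDF17}, which builds on~\cite{FS}. We include the proof.

\begin{proposition}\label{prop:irred}
Suppose that $F/\Q$ is Galois and that $A$ has good reduction at a prime $\fq_0$. Then $\rhobar$ is irreducible if $p$ is large in terms of $F$, $E$, and $\fq_0$.
\end{proposition}

\begin{proof}
Suppose that $\rhobar=\theta\oplus\theta'$. The variety $A$ is semistable over $F(A[15])$. Hence $\theta^M$ is unramified at all places not above $p$, including the real ones, for the even integer $M=\#\mathrm{GL}_{2\dim A}(\Z/15\Z)$.

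Fix a homomorphism $\calO_F\to\Fbar_p$. Composing it with the elements $\tau\in\Gal(F/\Q)$ gives every such homomorphism exactly once. So the digits in~\eqref{eq:raynaud} for $\theta$, at all the primes above $p$, form a vector $(\nu_\tau)_\tau$ with entries in $\{0,1\}$. Global reciprocity for $\theta^M$ shows that
\[p\ \Big|\ \Nm_{F/\Q}\Bigl(\prod_\tau\tau(\epsilon)^{M\nu_\tau}-1\Bigr)\qquad\text{for all }\epsilon\in\calO_F^*.\]
For each non-constant vector, Dirichlet's unit theorem provides an $\epsilon$ for which this norm is non-zero. There are finitely many vectors, so for large $p$ ours is constant. After interchanging $\theta$ and $\theta'$ if necessary, it is zero. Then $\theta^M$ is everywhere unramified, and $\theta^{Mh}=1$, where $h$ is the class number of $F$.

We may assume $\fq_0\nmid p$. It follows that $p$ divides the norm of the resultant of $T^{Mh}-1$ and $T^2-a_{\fq_0}(A)T+\Nm\fq_0$. The roots of the latter polynomial and of its conjugates have absolute value $\sqrt{\Nm\fq_0}$. So the resultant is non-zero and lies in a finite set, which bounds $p$.
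\end{proof}

\section{Modularity of $A_r(t)$}\label{sec:mod}

We follow Darmon's strategy of propagating modularity through congruences~\cite{Dar99}, here along $A_3$, $A_{3r}$, $A_r$. Mocanu, Pacetti, and Villagra Torcomian~\cite{MPV} have recently carried out this strategy in much greater generality. Their theorem covers the motives of Case I, and those of Case II under a condition on $t$. Since we can afford finitely many exceptions, a short argument deals with both cases.

\begin{lemma}\label{lem:monodromy}
Let $(N,\ell)$ be $(3,r)$ or $(r,3)$. Let $\Gamma\subset\mathrm{GL}_2(\Fbar_\ell)$ be the geometric monodromy group of the $\chi_N$-eigenspace of $J_N(t)[\ell]\otimes\Fbar_\ell$, as $t$ varies in $\PP^1\smallsetminus\{0,1,\infty\}$. Then $\Gamma$ is irreducible, and the local monodromy at $t=1$ is unipotent of order $\ell$.
\end{lemma}

\begin{proof}
Let $M_0,M_1,M_\infty$ be the local monodromies, with $M_0M_1M_\infty=1$. Take $\zeta_N=e^{2\pi i/N}$, and let $\omega\in\Fbar_\ell$ be the reduction of $\chi_N(\sigma)$. It has order $N$. Lemma~\ref{lem:models}(b) over $\C[[t-1]]$ shows that $M_1$ is unipotent. Likewise $M_0$ is unipotent if $N\mid k$.

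If $N\nmid k$, apply Lemma~\ref{lem:models}(c) over $\C[[\tau]]$ with $t=\tau^N$. The automorphism $\tau\mapsto\zeta_N\tau$ acts on the curves~\eqref{eq:components} by $Y_1\mapsto\zeta_N^{-k}Y_1$ and $Y_2\mapsto\zeta_N^kY_2$. Each of these covers has three branch points, so each contributes one dimension to the eigenspace. Thus $M_0$ has eigenvalues $\omega^{\pm k}$, whether or not $N\mid k$. By the symmetry $t\mapsto1/t$, the eigenvalues of $M_\infty$ are $\omega^{\pm(k+m)}$.

These two pairs are different, since $N$ divides neither $m$ nor $m+2k$. If $\Gamma$ were reducible, or if $M_1=1$, the relation $M_0M_1M_\infty=1$ would force them to agree.
\end{proof}

\begin{lemma}\label{lem:faltings}
Let $(N,\ell)$ be $(3,r)$ or $(r,3)$, and let $L\supseteq\Q(\zeta_{3r})$ be a number field. For all but finitely many $t\in\Q\cap\varphi(L)$, the representation $\rhobar_{A_N(t),\ell}$ is irreducible on $G_L$.
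\end{lemma}

\begin{proof}
Over $\C$, the map $\varphi$ is a dihedral or cyclic Galois cover, unramified outside $\{0,1,\infty\}$. The fibre over $1$ is $\mu_r$, with ramification index $2$ or $1$. Pull back the local system of Lemma~\ref{lem:monodromy} along $\varphi$. Its monodromy group $\Gamma'$ is normal in $\Gamma$. As $\ell$ is odd, its local monodromy at each point of $\mu_r$ is unipotent of order $\ell$. A line fixed by $\Gamma'$ would therefore be unique, and hence fixed by $\Gamma$. So $\Gamma'$ is irreducible.

The local system is defined over $L$, with coefficients in a finite field. Let $\F$ be the quadratic extension of that field. The action on $\PP^1(\F)$ defines a finite cover $Z$ of the $s$-line over $L$. If $\rhobar_{A_N(\varphi(s)),\ell}$ is reducible on $G_L$, then $G_L$ fixes a line defined over $\F$, and $s$ lifts to $Z(L)$.

A geometric component of $Z$ corresponds to a $\Gamma'$-orbit, of size $D\geq2$ say. A unipotent element of order $\ell$ fixes at most one point of this orbit, and permutes the other points in cycles of length $\ell$. So $D\geq3$, and by Riemann--Hurwitz the genus $g_Z$ of the component satisfies
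\[2g_Z-2\ \geq\ -2D+r(D-1)\Bigl(1-\frac1\ell\Bigr)\ \geq\ -2D+\frac{10}{3}(D-1)\ >\ 0.\]
By Faltings' theorem~\cite{Fal}, the set $Z(L)$ is finite.
\end{proof}

\begin{proposition}\label{prop:modular}
Let $L\supseteq\Q(\zeta_{3r})$ be a number field. For all but finitely many $t\in\Q\cap\varphi(L)$, the variety $A_r(t)/K$ is modular.
\end{proposition}

\begin{proof}
Discard the exceptions in Lemma~\ref{lem:faltings}. Let $F=K_{3r}$, so that $F(\zeta_3)=F(\zeta_r)=\Q(\zeta_{3r})$. The character $\chi_{3r}$ is congruent to $\chi_3$ modulo primes above $r$, and to $\chi_r$ modulo primes above $3$. By~\eqref{eq:trace}, Chebotarev, and Brauer--Nesbitt,
\[\rhobar_{A_{3r},r}\simeq\rhobar_{A_3,r}\qquad\text{and}\qquad\rhobar_{A_{3r},3}\simeq\rhobar_{A_r,3}\qquad\text{on }G_{\Q(\zeta_{3r})}.\]
These restrictions are irreducible. So both isomorphisms hold on $G_F$, up to a twist by the quadratic character of $\Q(\zeta_{3r})/F$.

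The elliptic curve $A_3$ is modular over $\Q$ by~\cite{BCDT}, and hence over $F$ by solvable base change~\cite{Lan}. Theorem~\ref{thm:lifting}(a) with $\ell=r$ shows that $A_{3r}/F$ is modular. A second application, with $\ell=3$, shows that $A_r/F$ is modular. Finally, $F/K$ is quadratic and $\rho_{A_r,3}$ is irreducible on $G_F$, so $A_r/K$ is modular by cyclic descent~\cite{Lan}.
\end{proof}

\section{A multi-Frey proof of Theorems~\ref{thm:I} and~\ref{thm:II}}\label{sec:multi}

We now produce a fixed prime of good reduction for $A_r(t)$. The elliptic curves used for this are variants of those of Freitas~\cite{Fre} and Anni--Siksek~\cite{AS}. We need two facts about elliptic curves over a fixed totally real Galois number field $F$.
\begin{enumerate}[(E1)]
\item The non-modular ones have only finitely many $j$-invariants~\cite{FLS}.
\item If $p$ is large in terms of $F$, then any elliptic curve that is semistable above $p$ has irreducible mod $p$ representation~\cite[Theorem 2]{FS}. Being odd, this representation is absolutely irreducible.
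\end{enumerate}

\begin{proposition}\label{prop:aux}
There is a prime $\ell_0\nmid rd$, depending only on $r$ and $d$, such that $\ell_0\nmid w$ for every non-trivial primitive solution with $p$ large.
\end{proposition}

\begin{proof}
Let $F$ be the splitting field of the forms in $\mathcal H$. It is totally real by Lemma~\ref{lem:descent}(i). Write each $H\in\mathcal H$ as $\lambda\prod_iL_i^{e_i}$, with $\lambda\in F^*$ and pairwise non-proportional linear forms $L_i\in\calO_F[U,V]$. Choose a finite set $T$ of rational primes such that $2rd$, all the $\lambda$, and all the determinants $\det(L_i,L_j)$ with $i\neq j$ are units outside $T$. Fix a prime $\ell_0\notin T$ and a prime $\mathfrak l\mid\ell_0$ of $F$.

Take a solution with $p$ large, and let $H(u,v)=d^2w^{2p}$ as in Lemma~\ref{lem:descent}(ii). The numbers $L_i(u,v)$ are non-zero. Since $\gcd(u,v)=1$, a prime of $F$ not above $T$ divides at most one of them. As $p>\deg H$, its exponent there is divisible by $p$.

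Suppose that $\ell_0\mid w$. After renumbering, $\mathfrak l\mid L_1(u,v)$. Put
\[\alpha_1=\det(L_2,L_3)L_1(u,v),\quad\alpha_2=\det(L_3,L_1)L_2(u,v),\quad\alpha_3=\det(L_1,L_2)L_3(u,v).\]
Then $\alpha_1+\alpha_2+\alpha_3=0$. The elliptic curve
\[W:\quad Y^2=X(X-\alpha_1)(X+\alpha_2)\]
has invariants $\Delta=16(\alpha_1\alpha_2\alpha_3)^2$ and $c_4=16(\alpha_1^2+\alpha_1\alpha_2+\alpha_2^2)$. At every prime not above $T$, this model is minimal and semistable, and the valuation of $\Delta$ is divisible by $p$. By the theory of the Tate curve, $W$ is $(T,p)$-finite.

At $\mathfrak l$ the reduction is multiplicative, with $\ord_{\mathfrak l}j(W)\leq-2p$. So for large $p$, the curve $W$ is modular by (E1), and $\rhobar_{W,p}$ is irreducible by (E2). Proposition~\ref{prop:LL}(b), applied at $\mathfrak l$, now bounds $p$.
\end{proof}

\subsection*{Completing the proofs}

Consider a non-trivial primitive solution with $p$ large and $w$ even; recall that the last condition is automatic in Case I. Let $A=A_r(t)/K$, and let $S$ be the set of primes dividing $rd$. Note that $2\notin S$.

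By Proposition~\ref{prop:finite}, the variety $A$ is $(S,p)$-finite and has toric reduction above $2$. By Propositions~\ref{prop:finite} and~\ref{prop:aux}, it has good reduction above $\ell_0$. Hence $\rhobar_{A,p}$ is irreducible by Proposition~\ref{prop:irred}. From~\eqref{eq:t} we have $\ord_2\bigl(t(1-t)\bigr)\geq p$, so for large $p$ the number $t$ avoids any given finite set. Thus $A$ is modular by Lemma~\ref{lem:descent}(iii) and Proposition~\ref{prop:modular}.

Proposition~\ref{prop:LL}(b), applied at a prime above $2$, now bounds $p$ in terms of $r$ and $d$. This proves Theorems~\ref{thm:I} and~\ref{thm:II}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:FC}]
We may replace $r$ by one of its prime factors. For $r=2$ and $r=3$ there are no non-trivial primitive solutions, by Darmon--Merel~\cite{DM} and Poonen~\cite{Poo}, together with~\cite{BCDT}. For $r\geq5$, Theorem~\ref{thm:I} bounds $n$, and each remaining $n\geq2$ gives finitely many solutions by~\cite{DG}.
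\end{proof}

\section{The case $r\mid c$}\label{sec:regular}

In this section we are in Case II. The use of regularity follows Darmon's treatment of signature $(p,p,r)$ in~\cite[\S3]{Dar00}; see also~\cite{BCDF17,FKS}. We first need the reduction of $A_r(t)$ at $\fr$. An explicit analogue of the next lemma, for signatures with two distinct fixed primes, is proved in~\cite{CPV}.

\begin{lemma}\label{lem:wild}
If $t\in\Q\smallsetminus\{0,1\}$ and $\ord_r(t-1)$ is large, then $A_r(t)$ has potentially toric reduction at $\fr$.
\end{lemma}

\begin{proof}
Let $\overline M$ be the coarse moduli scheme of stable curves of genus $r-1$. It is projective over $\Z$, so the family $C_r(t)$ defines a morphism $\mu:\PP^1_\Q\to\overline M_\Q$. By Lemma~\ref{lem:models}(b) over $\Qbar[[t-1]]$, the point $\mu(1)$ represents a stable curve all of whose components are rational. This property is preserved under specialization, so it also holds for the reduction of $\mu(1)$ modulo $r$.

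The reduction map $\overline M(\Q_r)=\overline M(\Z_r)\to\overline M(\F_r)$ is locally constant. Hence for $t$ close enough to $1$, all components of the stable reduction of $C_r(t)$ are rational. So $J_r(t)$, and with it $A_r(t)$, has potentially toric reduction.
\end{proof}

\begin{lemma}\label{lem:eis}
Let $\fq$ be a prime of $K$ with $\Nm\fq\equiv1\pmod r$ at which $A_r(t)$ has good reduction. Then $a_\fq(A_r(t))\equiv2\pmod\fr$.
\end{lemma}

\begin{proof}
For $N=r$, the point count~\eqref{eq:trace} is already valid over $\Q(\zeta_r)$, with the $r$-th power residue character. Its $q-3$ terms are $r$-th roots of unity, and $-(q-3)\equiv2\pmod r$. By Chebotarev, $\rhobar_{A_r,r}$ has trace $2$ on all of $G_{\Q(\zeta_r)}$. This group contains a Frobenius element at $\fq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:III}]
Suppose that there are solutions with $r\mid c$ for infinitely many primes $p$. Here $S=\{r\}$ and $\ord_r(t-1)\geq p$. As in Section~\ref{sec:multi}, for large $p$ the variety $A=A_r(t)$ is $(S,p)$-finite and modular, and $\rhobar_{A,p}$ is irreducible. By Lemma~\ref{lem:wild} and Proposition~\ref{prop:LL}(a), there is a single newform $g$ over $K$ such that $\rhobar_{A,p}\simeq\rhobar_{g,p}$ for infinitely many of these $p$. Its level is a power of $\fr$, and it is a twist of Steinberg at $\fr$.

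Fix a prime $\fq$ of $K$ with $\Nm\fq\equiv1\pmod r$. By Proposition~\ref{prop:LL}(b), the variety $A$ has good reduction at $\fq$ once $p$ is large in terms of $\fq$. By the Weil bound, $a_\fq(A)$ then takes finitely many values as the solution varies. One of these values is congruent to $a_\fq(g)$ modulo primes above infinitely many $p$, and is therefore equal to it. Lemma~\ref{lem:eis} gives
\[a_\fq(g)\in\calO_K,\qquad a_\fq(g)\equiv2\pmod\fr.\]
This holds for every such $\fq$. So $\rhobar_{g,r}$ has trace $2$ and determinant $1$ on $G_{\Q(\zeta_r)}$, and $P=\rho_{g,r}(G_{\Q(\zeta_r)})$ is a pro-$r$ group.

Let $I\subseteq P$ be the image of an inertia group at the unique prime of $\Q(\zeta_r)$ above $r$. If $I\neq P$, then $I$ lies in an open normal subgroup of index $r$. Since $\rho_{g,r}$ is unramified outside $r$, this subgroup cuts out an everywhere unramified cyclic extension of $\Q(\zeta_r)$ of degree $r$. As $r$ is regular, we conclude that $I=P$.

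Because $g$ is a twist of Steinberg at $\fr$, its Galois representations come from a factor of the Jacobian of a Shimura curve, and this factor has potentially toric reduction at $\fr$ by~\cite{Car}. Hence $\rho_{g,r}$ is reducible on the decomposition group at $\fr$. Since $I=P$, it is reducible on $G_{\Q(\zeta_r)}$. But it is irreducible on $G_K$, as $g$ is cuspidal, so $g$ has complex multiplication by $\Q(\zeta_r)$. A form with complex multiplication is nowhere a twist of Steinberg, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:first}]
As in Section~\ref{sec:curves}, we may assume that $n$ is prime. Theorem~\ref{thm:II} shows that $c$ is odd. Then $r\nmid c$ by Theorem~\ref{thm:III} if $r$ is regular, and by~\cite[Theorem 1.4]{BCDF26} in the other case. The irregular primes below $157$ are $37$, $59$, $67$, $101$, $103$, $131$, and $149$. The number $2$ has order $51$ modulo $103$ and is a primitive root modulo the others, so it is inert in $K$ each time.
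\end{proof}

\section{Scope of the methods}\label{sec:scope}

The two Frey objects have complementary defects. For the elliptic curves, irreducibility is known, but the primes above $2$ stay in the level. For example, the minimal discriminant of the curve in~\cite{AS} has valuation congruent to $-4$ modulo $p$ at these primes. This is why arguments using elliptic curves alone require information on newforms or $S$-units for each $r$. For $A_r(t)$, the primes above $2$ leave the level, but no analogue of Merel's theorem is available.

Our arguments do not treat $x^{2\ell}+y^{2m}=z^r$ with $\ell$ and $m$ varying independently, because Proposition~\ref{prop:finite} uses the same exponent at $t=0$ and at $t=1$. Nor do they treat solutions of $x^r+y^r=z^n$ with $\gcd(c,2r)=1$. There, the newform with complex multiplication that comes from $(1,0,1)$ is not eliminated.

\begin{thebibliography}{99}

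\bibitem{AS} S.~Anni and S.~Siksek, \emph{Modular elliptic curves over real abelian fields and the generalized Fermat equation $x^{2\ell}+y^{2m}=z^p$}, Algebra Number Theory 10 (2016).

\bibitem{Ben} M.~A.~Bennett, \emph{The equation $x^{2n}+y^{2n}=z^5$}, J. Th\'eor. Nombres Bordeaux 18 (2006).

\bibitem{BCDF17} N.~Billerey, I.~Chen, L.~Dieulefait, and N.~Freitas, \emph{A result on the equation $x^p+y^p=z^r$ using Frey abelian varieties}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{BCDF19} \bysame, \emph{A multi-Frey approach to Fermat equations of signature $(r,r,p)$}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{BCDF25} \bysame, \emph{On Darmon's program for the generalized Fermat equation}, I, J. Reine Angew. Math. 822 (2025), expanded version arXiv:2205.15861; II, Math. Comp. 94 (2025).

\bibitem{BCDF26} \bysame, \emph{Legendre descent for generalized Fermat equations}, arXiv:2612.35775.

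\bibitem{Bla} D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in: Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem{BCDT} C.~Breuil, B.~Conrad, F.~Diamond, and R.~Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. 14 (2001).

\bibitem{BD} C.~Breuil and F.~Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{BK} A.~Brumer and K.~Kramer, \emph{The conductor of an abelian variety}, Compositio Math. 92 (1994).

\bibitem{Car} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem{CPV} P.-J.~Cazorla Garc\'ia, A.~Pacetti, and L.~Villagra Torcomian, \emph{Trivial solutions in generalized Fermat equations}, arXiv:2611.10667.

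\bibitem{CK} I.~Chen and A.~Koutsianas, \emph{A modular approach to Fermat equations of signature $(p,p,5)$ using Frey hyperelliptic curves}, arXiv:2210.02316.

\bibitem{CHT} L.~Clozel, M.~Harris, and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{Dar99} H.~Darmon, \emph{Modularity of fibres in rigid local systems}, Ann. of Math. 149 (1999).

\bibitem{Dar00} \bysame, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem{DM} H.~Darmon and L.~Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. 490 (1997).

\bibitem{Fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

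\bibitem{Fre} N.~Freitas, \emph{Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$}, Math. Z. 279 (2015).

\bibitem{FKS} N.~Freitas, A.~Kraus, and S.~Siksek, \emph{Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem}, Adv. Math. 363 (2020).

\bibitem{FLS} N.~Freitas, B.~V.~Le Hung, and S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).

\bibitem{FS} N.~Freitas and S.~Siksek, \emph{Criteria for irreducibility of mod $p$ representations of Frey curves}, J. Th\'eor. Nombres Bordeaux 27 (2015).

\bibitem{GP} F.~Golfieri Madriaga and A.~Pacetti, \emph{Hypergeometric motives and the generalized Fermat equation}, arXiv:2412.08804.

\bibitem{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I), Lecture Notes in Math. 288, Springer, 1972.

\bibitem{KT} C.~Khare and J.~A.~Thorne, \emph{Automorphy of some residually $S_5$ Galois representations}, Math. Z. 286 (2017).

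\bibitem{Lan} R.~P.~Langlands, \emph{Base change for $\mathrm{GL}(2)$}, Ann. of Math. Studies 96, Princeton, 1980.

\bibitem{MJ} P.~Michaud-Jacobs, \emph{On some generalized Fermat equations of the form $x^2+y^{2n}=z^p$}, Mathematika 68 (2022).

\bibitem{Moc} D.~Mocanu, \emph{Asymptotic Fermat for signatures $(r,r,p)$ using the modular approach}, arXiv:2212.10627.

\bibitem{MPV} D.~Mocanu, A.~Pacetti, and L.~Villagra Torcomian, \emph{On modularity of totally real rank $2$ hypergeometric motives and Darmon's program}, arXiv:2612.18507.

\bibitem{Poo} B.~Poonen, \emph{Some Diophantine equations of the form $x^n+y^n=z^m$}, Acta Arith. 86 (1998).

\bibitem{Ray} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem{Rib} K.~A.~Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

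\bibitem{Sah} S.~Sahoo, \emph{Effective generalized Fermat equation of signature $(2p,2q,r)$ with odd narrow class number}, arXiv:2509.21083.

\end{thebibliography}

\end{document}
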